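# The Picard group of the $E(2)$-local category at $p=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Picard group of the $E(2)$-local stable homotopy category at $p=2$ is $\mathbb Z\oplus(\mathbb Z/8)^2\oplus(\mathbb Z/2)^2$. This completes the computation of these groups at heights at most two. The map from the torsion subgroup to the exotic $K(2)$-local Picard group is neither injective nor surjective. As a consequence, at least seven eighths of the exotic invertible $K(2)$-local spectra are not localizations of finite spectra.

## 1. Introduction

In this article we classify the invertible $E(2)$-local spectra at the prime $2$. We do so by comparing the low-degree cohomology of the Morava stabilizer group, computed in [BBG+a] from the algebraic duality resolution, with its $v_1$-localization.

We begin with notation. Let $\mathbf E$ be the Morava $E$-theory of the supersingular elliptic curve over $\mathbb F_4$, let $\mathbb G$ be the extended stabilizer group, and put $\hat S=L_{K(2)}S^0$. Hovey and Sadofsky [HS99] split the Picard group of the $E(n)$-local category as
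$$\mathrm{Pic}(L_n)\cong\mathbb Z\oplus\mathrm{Pic}^0(L_n).$$
Here $\mathbb Z$ is generated by $L_nS^1$, and $\mathrm{Pic}^0(L_n)$ consists of the $X$ with $E(n)_*X\cong E(n)_*$ as comodules. The $K(n)$-local analogue of $\mathrm{Pic}^0(L_n)$ is the exotic Picard group $\kappa_n$, and localization gives a homomorphism $\mathrm{Pic}^0(L_n)\to\kappa_n$.

Hovey and Sadofsky proved that $\mathrm{Pic}^0(L_n)=0$ for $2p-2>n^2+n$, and that $\mathrm{Pic}^0(L_1)\cong\mathbb Z/2$ at $p=2$. At $p=3$, after work of Kamiya–Shimomura [KS04], Goerss–Henn–Mahowald–Rezk [GHMR15] showed that $\mathrm{Pic}^0(L_2)\cong\kappa_2\cong(\mathbb Z/3)^2$. In all these cases the localization map is an isomorphism. For $n\le 2$ this leaves $n=p=2$. There $\kappa_2\cong(\mathbb Z/8)^2\oplus(\mathbb Z/2)^3$ by [BBG+b], but to our knowledge the $E(2)$-local group has not been determined.

Our *first* result computes it.

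**Theorem 1.1.** *At $p=2$,*
$$\mathrm{Pic}(L_2)\cong\mathbb Z\oplus(\mathbb Z/8)^2\oplus(\mathbb Z/2)^2 .$$
*Every $X\in\mathrm{Pic}^0(L_2)$ satisfies $L_1X\simeq L_1S^0$, and there is an exact sequence*
$$0\to(\mathbb Z/2)^2\to\mathrm{Pic}^0(L_2)\xrightarrow{L_{K(2)}}\kappa_2\to(\mathbb Z/2)^3\to0 .$$

Our *second* result lists some consequences. Part (3) bears on a question raised in [BBG+b], which goes back to ideas of Mahowald: which elements of $\kappa_2$ are localizations of finite complexes?

**Corollary 1.2.** *Let $p=2$.*

1. *There are exactly three non-trivial invertible $E(2)$-local spectra $X$ with $L_{K(i)}X\simeq L_{K(i)}S^0$ for $i=0,1,2$.*
2. *The non-trivial element of $\mathrm{Pic}^0(L_1)$ is not the localization of an invertible $E(n)$-local spectrum for any $n\ge2$.*
3. *At least $448$ of the $512$ elements of $\kappa_2$ are not $K(2)$-localizations of finite spectra.*

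**Open Problem.** Decide which of the remaining $64$ elements of $\kappa_2$ are localizations of finite spectra. Our methods do not address this.

### 1.1. Subgroups

Let $\mathbb W=W(\mathbb F_4)$, and put
$$\mathcal O=\mathbb W\langle T\rangle/(T^2+2,\ Tw-\bar wT),\qquad D=\mathcal O[1/2].$$
Then $\mathbb G=\mathcal O^\times\rtimes\mathrm{Gal}\cong D^\times/\langle-2\rangle$. The determinant $\mathbb G\to\mathbb Z_2^\times$ gives homomorphisms
$$\zeta\colon\mathbb G\to\mathbb Z_2^\times/(\pm1)\cong\mathbb Z_2,\qquad \chi\colon\mathbb G\to(\mathbb Z/4)^\times\cong\mathbb Z/2 .$$
We use the usual finite subgroups $Q_8\subset G_{24}\subset G_{48}$. Both $\zeta$ and $\chi$ vanish on $G_{24}$.

Let $\mathbb G^1=\ker\zeta$, let $\psi$ generate $\mathbb G/\mathbb G^1$ topologically, and write $R=\mathbf E^{h\mathbb G^1}$. There is a fiber sequence
$$\hat S\to R\xrightarrow{\psi-1}R .$$
Its boundary map $\partial$ is $\hat S$-linear, and $\partial(1)=\zeta\in\pi_{-1}\hat S$.

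### 1.2. Cohomology classes

All group cohomology is continuous. The Adams–Novikov classes $\eta,\nu,\mu,\sigma$ lie in $H^1(\mathbb G,\mathbf E_t)$ for $t=2,4,6,8$ respectively. Let $\delta$ be the connecting map for $\mathbf E_*\xrightarrow{2}\mathbf E_*\to\mathbf E_*/2$, and let $\beta$ be its reduction modulo $2$. Then $\delta v_1=\eta$. Modulo $2$ we have $\mu=v_1^2\eta$ and $v_1\nu=0$.

Besides $\zeta\in H^1(\mathbb G,\mathbf E_0)$, the two main classes are
$$\boxed{\tilde\chi=\delta(\chi)\in H^2(\mathbb G,\mathbf E_0)},\qquad\boxed{x=\delta(v_1\chi)\in H^2(\mathbb G,\mathbf E_2)} .$$
Their reductions are $\chi^2$ and $\eta\chi+v_1\chi^2$. The class $x$ is the Massey product $\langle\tilde\chi,2,\eta\rangle$, written $[\eta\chi]$ in [BBG+a]. We also use the class $e\in H^3(\mathbb G,\mathbf E_0)$ of that paper, and a generator $k$ of $H^4(G_{24},\mathbb Z_2)\cong\mathbb Z/8$.

### 1.3. Strategy and organization of the paper

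The method of [BBG+a] is to recover integral cohomology from mod $2$ cohomology, and then to determine differentials by mapping to the $v_1$-localization. We apply the first step to the $v_1$-localized groups themselves. We then regard the comparison map of the second step as the gluing map of the chromatic fracture square. Its cokernel produces new invertible spectra, and the classes it detects obstruct the lifting of elements of $\kappa_2$.

Section 2 states the results we quote, and Section 3 computes the integral $v_1$-localized spectral sequence. Section 4 carries out the gluing, following the idea used at $p=3$ in [GHMR15]. Sections 5 and 6 determine the kernel and the image of $\mathrm{Pic}^0(L_2)\to\kappa_2$. Section 7 solves the extension problem.

## 2. The $K(2)$-local input

Nothing in this section is new.

**Theorem 2.1** ([BBG+a, §§2.3, 4, 6–8]).

1. *For $0\le t<12$ we have $H^*(\mathbb G,\mathbf E_t)\cong H^*(\mathbb G^1,\mathbf E_t)\{1,\zeta\}$. The group $H^0(\mathbb G^1,\mathbf E_t)$ is $\mathbb Z_2$ for $t=0$ and is zero for $t=2,4$. Moreover,*
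$$\begin{aligned}
H^1(\mathbb G^1,\mathbf E_2)&=\mathbb Z/2\{\eta\},& H^1(\mathbb G^1,\mathbf E_4)&=\mathbb Z/4\{\nu\},\\
H^2(\mathbb G^1,\mathbf E_2)&=\mathbb Z/2\{x\},& H^3(\mathbb G^1,\mathbf E_4)&=\mathbb Z/2\{\eta x\},\\
H^3(\mathbb G^1,\mathbf E_2)&=\mathbb Z/2\{\eta\tilde\chi\},& H^4(\mathbb G^1,\mathbf E_4)&=\mathbb Z/2\{\eta^2\tilde\chi\}\oplus\mathbb Z/4\{\nu e\}.
\end{aligned}$$
2. *In the homotopy fixed point spectral sequence for $\mathbb G$, the classes $\eta,\sigma,\zeta,\tilde\chi,x$ are $d_3$-cycles, and $d_3\mu=\eta^4$.*
3. *We have $H^2(G_{24},\mathbf E_2)=0$ and $H^5(G_{24},\mathbf E_4)=\mathbb W/4\{\nu k\}$.*

**Theorem 2.2** ([BGH22, Theorems 8.2.5, 8.2.6 and §9]).

1. *There is an isomorphism of rings*
$$v_1^{-1}H^*(\mathbb G,\mathbf E_*/2)\cong\mathbb F_2[v_1^{\pm1},\eta,\sigma,\chi,\zeta]/(\sigma^2,\chi^3,\zeta^2).$$
*The same holds for $\mathbb G^1$ with $\zeta$ omitted.*
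2. *The class $\tilde\chi$ detects an element of order $2$ in $\pi_{-2}R$, and $\pi_0R\cong\mathbb Z_2\oplus\mathbb Z/4\oplus\mathbb Z/8$.*

The Morava module of $Y\in\kappa_2$ has a $\mathbb G$-invariant generator $\iota$. For a closed subgroup $H$, let $\kappa(H)\subset\kappa_2$ consist of the $Y$ for which $\iota$ is a permanent cycle in the spectral sequence for $\mathbf E^{hH}\wedge Y$.

Two constructions of elements of $\kappa_2$ are studied in [BBG+b].

- Let $\Lambda\subset\pi_0R$ be the kernel of the $\mathbf E$-Hurewicz map, that is, the torsion ideal. For $\alpha\in1+\Lambda$, let $X(\alpha)$ be the fiber of $\psi-\alpha\colon R\to R$. The map $X(\alpha)\to R$ sends $\iota$ to $1$.
- Let $V$ be an oriented virtual representation, of dimension zero, of a finite quotient of $\mathbb G$. Put $J(V)=(\mathbf E\wedge S^V)^{h\mathbb G}$.

Write $\mathbb C_\chi$ for the complex character defined by $\chi$.

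**Theorem 2.3** ([BBG+b]). *We have $\kappa_2\cong(\mathbb Z/8)^2\oplus(\mathbb Z/2)^3$ and $\kappa(\mathbb G^1)\subset\kappa(G_{48})$. Furthermore:*

1. *The element $\psi$ acts trivially on $\pi_0R$, and $\alpha\mapsto X(\alpha)$ is an isomorphism*
$$1+\Lambda\cong\kappa(\mathbb G^1)\cong\mathbb Z/8\oplus(\mathbb Z/2)^2 .$$
2. *The quotient $\kappa(G_{48})/\kappa(\mathbb G^1)$ is $\mathbb Z/2$, generated by $J(\mathbb C_\chi-\mathbb C)$.*
3. *The quotient $\kappa_2/\kappa(G_{48})$ is $\mathbb Z/8$.*

## 3. The $v_1$-localized spectral sequence for $\mathbf E_*$

### 3.1. Four spectral sequences

For an $E(2)$-local spectrum $X$, let $C^\bullet(X)=\mathbf E^{\wedge(\bullet+1)}\wedge X$. Applying localizations termwise gives a commutative square
$$\begin{array}{ccc}
C^\bullet(X)&\longrightarrow&L_{K(2)}C^\bullet(X)\\
\downarrow&&\downarrow\\
L_{K(1)}C^\bullet(X)&\longrightarrow&L_{K(1)}L_{K(2)}C^\bullet(X).
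\end{array}\tag{3.1}$$
We name the four spectral sequences $\mathrm{SS}_{\le2}$ and $\mathrm{SS}_2$ (top row), and $\mathrm{SS}_1$ and $\mathrm{SS}_{1,2}$ (bottom row). Their $E_2$-terms for the sphere are denoted $H^{s,t}_{\le2}$, $H_2^{s,t}$, $H_1^{s,t}$ and $H_{1,2}^{s,t}$. These vanish for odd $t$.

By [HSt05], $H_{\le2}$ is the $E(2)$-based Adams–Novikov $E_2$-term. Also $H_2^{s,t}=H^s(\mathbb G,\mathbf E_t)$.

The map $L_2S^0\to\mathbf E$ is descendable by the Hopkins–Ravenel theorem; see [Mat16, §§3–4]. So the Tot tower of $C^\bullet(X)$ is pro-constant, and it remains so after applying an exact functor. Hence all four spectral sequences have a horizontal vanishing line on a finite page, and they converge strongly to the homotopy of the corresponding localizations of $X$.

For $X\in\mathrm{Pic}^0(L_2)$, each $E_2$-term is free of rank one over that of the sphere, on a class $\iota\in E_2^{0,0}$. For $Y\in\kappa_2$ the same is true of $\mathrm{SS}_2$ and $\mathrm{SS}_{1,2}$. If $\iota$ survives to $E_r$, it identifies that page with the $E_r$-page of the sphere. By the Leibniz rule, $d_r\iota$ is then additive under smash products. These are the invariants used in [HS99, KS04, BBG+b].

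### 3.2. From mod 2 to integral coefficients

The cochain complexes computing $H_1$ and $H_{1,2}$ are torsion free and $2$-complete. Modulo $2$, the cohomology of the second is the ring of Theorem 2.2(1). The cohomology of the first is the subring $\mathbb F_2[v_1^{\pm1},\eta,\sigma]/(\sigma^2)$, by the change of rings theorem of [HS99] and [Rav86, Chapter 5].

Put $a=v_1^2$ and $\zeta_1=v_1^{-4}\sigma$, of bidegrees $(s,t)=(0,4)$ and $(1,0)$. Define
$$P=\mathbb F_2[a^{\pm1},\eta,\zeta_1]/(\zeta_1^2),\qquad N=P\otimes\mathbb F_2\{1,\zeta\}\otimes\mathbb F_2\{1,\tilde\chi,x\}.$$
We view $N$ inside the mod $2$ ring. There $x^2=\eta^2\tilde\chi$.

**Lemma 3.2.** *Reduction modulo $2$ gives ring maps $H_1\to P$ and $H_{1,2}\to N$. They are isomorphisms in bidegree $(s,t)$ if $s\ge3$ or $t\equiv2\pmod4$. Their images contain all multiples of $\eta$, $\tilde\chi$ and $x$ in the target. In bidegree $(0,0)$ both integral groups are $\mathbb Z_2$. The same statements hold for the $E_2$-term of $\mathrm{SS}_{1,2}(R)$, with $\zeta$ omitted.*

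*Proof.* We treat $H_{1,2}$. The other two cases are obtained by omitting generators.

The mod $2$ cohomology is free over $P\{1,\zeta\}$ on the classes
$$1,\quad v_1,\quad \chi,\quad \chi^2,\quad v_1\chi,\quad \eta\chi+v_1\chi^2 .$$
The derivation $\beta$ is $P\{1,\zeta\}$-linear, and
$$\beta v_1=\eta,\qquad\beta\chi=\chi^2,\qquad\beta(v_1\chi)=\eta\chi+v_1\chi^2 .$$
Thus $\ker\beta=N$, and $\operatorname{im}\beta$ is the ideal $(\eta,\tilde\chi,x)$ of $N$. The homology of $\beta$ is $\mathbb F_2[a^{\pm1}]\{1,\zeta_1,\zeta,\zeta_1\zeta\}$. It is concentrated in bidegrees with $s\le2$ and $4\mid t$.

The mod $2$ cohomology is finite in each bidegree, so each $H_{1,2}^{s,t}$ is a finitely generated $\mathbb Z_2$-module. A summand $\mathbb Z_2$, or $\mathbb Z/2^j$ with $j\ge2$, contributes to the homology of $\beta$ in the same bidegree. So outside the bidegrees just listed, $H_{1,2}^{s,t}$ is elementary abelian and maps isomorphically to $\operatorname{im}\beta=\ker\beta$.

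Finally, $H_{1,2}^{0,0}$ is torsion free, contains $1$, and has rank at most one modulo $2$. ∎

We can now describe the comparison map in the degrees that matter.

**Proposition 3.3.**

1. *The map $H_2^{s,2}\oplus H_1^{s,2}\to H_{1,2}^{s,2}$ is bijective for $s=2$ and injective for $s=3$.*
2. *For $s\ge3$, every multiple of $\nu$ in $H_2^{s,t}$ maps to zero in $H_{1,2}^{s,t}$. The same holds for $R$.*
3. *The image of $H_2^{4,4}\oplus H_1^{4,4}\to H_{1,2}^{4,4}$ is spanned by $\eta^2\tilde\chi$, $\eta\zeta x$ and $a^{-1}\eta^4$.*

*Proof.* Theorem 2.1 and Lemma 3.2 give the following bases.

| $(s,t)$ | $H_2^{s,t}$ | $H_1^{s,t}$ |
|---|---|---|
| $(2,2)$ | $x,\ \eta\zeta$ | $\eta\zeta_1$ |
| $(3,2)$ | $\eta\tilde\chi,\ \zeta x$ | $a^{-1}\eta^3$ |
| $(4,4)$ | $\eta^2\tilde\chi,\ \eta\zeta x,\ \nu e$ | $a^{-1}\eta^4$ |

Apart from $\nu e$, these are distinct basis monomials of $N$, and the first row exhausts $N^{2,2}$. This proves (1). Part (2) follows from $v_1\nu=0$ modulo $2$ and Lemma 3.2. Part (3) follows from (2) and the last row. ∎

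### 3.3. Differentials

**Proposition 3.4.** *For the sphere, $E_4^{s,*}=0$ for $s\ge5$ in $\mathrm{SS}_1$, and for $s\ge7$ in $\mathrm{SS}_{1,2}$. In stem zero, $\mathrm{SS}_{1,2}$ has $E_\infty^{0,0}=\mathbb Z_2$, and the other non-zero groups $E_\infty^{s,s}$ are $\mathbb F_2$-vector spaces with these bases:*

| $s$ | basis |
|---|---|
| $2$ | $\eta\zeta_1,\quad \eta\zeta,\quad x$ |
| $4$ | $\eta^2\tilde\chi,\quad \eta\zeta x,\quad \eta\zeta_1x,\quad \eta^2\zeta_1\zeta$ |
| $6$ | $\eta^2\zeta_1\zeta x$ |

*For $R$, delete the multiples of $\zeta$. In $\mathrm{SS}_1$, only $\eta\zeta_1$ remains.*

*Proof.* By Lemma 3.2, $\eta^{-1}H_{1,2}\cong\eta^{-1}N$, and $d_3$ induces a derivation $d$ of this ring. Since $a=\mu/\eta$ and $\zeta_1=a^{-2}\sigma$, Theorem 2.1(2) gives
$$d(a)=\eta^3,\qquad d(\eta)=d(\zeta_1)=d(\zeta)=d(\tilde\chi)=d(x)=0 .$$
The targets of $d_3$ have $s\ge3$, where $H_{1,2}$ embeds in $\eta^{-1}N$. So $d$ determines $d_3$. The homology of $(N,d)$ is
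$$\mathbb F_2[a^{\pm2}]\{1,\eta,\eta^2\}\otimes\mathbb F_2\{1,\zeta_1,\zeta,\zeta_1\zeta\}\otimes\mathbb F_2\{1,\tilde\chi,x\}.$$
It is concentrated in filtrations $s\le6$.

By Lemma 3.2, this homology agrees with $E_4^{s,t}$ when $s\ge6$, and also when $s=t>0$. Listing the monomials of stem zero gives the table. The listed classes cannot support longer differentials, as the targets have $s\ge7$. The only possible source of a longer differential hitting them is $\eta$, which is a permanent cycle.

The argument for $R$ is the same. For $\mathrm{SS}_1$, the homology of $(P,d)$ lies in filtrations $s\le3$, and it agrees with $E_4$ for $s\ge5$ and in positive filtration in stem zero. ∎

## 4. Gluing along the fracture square

**Lemma 4.1.** *We have $H_{\le2}^{3,2}=0$ and $8\cdot H_{\le2}^{5,4}=0$.*

*Proof.* The third Adams operation is a natural automorphism of the identity functor of evenly graded comodules. It follows that $3^{t/2}-1$ annihilates $H_{\le2}^{*,t}$. This proves the second claim. It also shows that, for $t\neq0$, these groups are unchanged by $2$-completing the cochain complex.

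After $2$-completion, the square (3.1) for the sphere is a pullback of spectra with even homotopy groups. So for $t\ne0$ we obtain a Mayer–Vietoris sequence
$$H_2^{s-1,t}\oplus H_1^{s-1,t}\to H_{1,2}^{s-1,t}\to H_{\le2}^{s,t}\to H_2^{s,t}\oplus H_1^{s,t}\to H_{1,2}^{s,t}.$$
The first claim now follows from Proposition 3.3(1). ∎

**Corollary 4.2.** *Let $X\in\mathrm{Pic}^0(L_2)$. Then $d_3\iota=0$ in all four spectral sequences, and $L_1X\simeq L_1S^0$. The class $d_5\iota$ in $\mathrm{SS}_{\le2}$ defines a homomorphism $\phi$ from $\mathrm{Pic}^0(L_2)$ to a group annihilated by $8$.*

*Proof.* The claims about $d_3$ and $\phi$ follow from Lemma 4.1. By Proposition 3.4, $\iota$ is then a permanent cycle in $\mathrm{SS}_1$. It detects an equivalence $L_{K(1)}S^0\to L_{K(1)}X$.

The class $\iota$ also gives a rational equivalence $L_0S^0\to L_0X$. The two agree in $\pi_0L_{K(1)}X\otimes\mathbb Q=\mathbb Q_2\iota$, so they glue to an equivalence $L_1S^0\to L_1X$. ∎

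Now let $Y\in\kappa_2$. In both $\mathrm{SS}_2(Y)$ and $\mathrm{SS}_{1,2}(Y)$, the groups in stems $0$ and $1$ are torsion, except for $E_2^{0,0}=\mathbb Z_2\iota$. So $\pi_0Y\to\pi_0L_{K(1)}Y$ is a rational isomorphism and $\pi_1L_{K(1)}Y$ is torsion. The fracture square for $L_1Y$ then gives
$$\pi_0L_1Y\cong\pi_0L_{K(1)}Y .$$
We call $u\in\pi_0L_1Y$ a *generator* if it is detected in $\mathrm{SS}_{1,2}$ by a unit multiple of $\iota$. Given a generator, let $X(Y,u)$ be the pullback of
$$Y\longrightarrow L_1Y\xleftarrow{\ u\ }L_1S^0 .$$

**Proposition 4.3.** *The spectrum $X(Y,u)$ lies in $\mathrm{Pic}^0(L_2)$, and its $K(2)$-localization is $Y$. Every element of $\mathrm{Pic}^0(L_2)$ has this form. Moreover,*
$$X(Y,u)\wedge X(Y',u')\simeq X\big(L_{K(2)}(Y\wedge Y'),uu'\big).$$

*Proof.* Let $X=X(Y,u)$. By construction $L_{K(2)}X\simeq Y$ and $L_1X\simeq L_1S^0$. The class $\iota$ identifies $L_{K(2)}(\mathbf E\wedge Y)$ with $\mathbf E$. So the fracture square for $\mathbf E\wedge X$ exhibits it as the pullback of
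$$\mathbf E\longrightarrow L_1\mathbf E\longleftarrow L_1\mathbf E .$$
The right-hand map is multiplication by the image of $u$ in $\pi_0L_1\mathbf E=\mathbf E_0$. This ring embeds in $\pi_0L_{K(1)}\mathbf E$, so that image is a unit.

Thus $\mathbf E\wedge X\simeq\mathbf E$, and $X$ is invertible by descent along $L_2S^0\to\mathbf E$. Its rational homology lies in degree zero, so $X\in\mathrm{Pic}^0(L_2)$.

Conversely, by Corollary 4.2 the fracture square of any $X\in\mathrm{Pic}^0(L_2)$ has the stated form. The product formula follows by comparing fracture squares. ∎

Write $\kappa'\subset\kappa_2$ for the image of $\mathrm{Pic}^0(L_2)$. We have shown:

**Corollary 4.4.** *An element $Y\in\kappa_2$ lies in $\kappa'$ if and only if $\iota$ is a permanent cycle in $\mathrm{SS}_{1,2}(Y)$. In that case $d_3\iota=0$ in $\mathrm{SS}_2(Y)$.*

## 5. The kernel

### 5.1. Some homotopy classes

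We recall from [Rav84] that $\pi_2L_{K(1)}S^0\cong\mathbb Z/2$ and $\pi_3L_{K(1)}S^0\cong\mathbb Z/8\{\nu\}$. Let $\tau\in\pi_0L_1S^0$ be the element of order two. It is detected by $\eta\zeta_1$, and $K(1)$-locally it is $\eta$ times a class in $\pi_{-1}$. Since $\eta^3=4\nu$, we get $\eta^2\tau=0$ in $\pi_2L_{K(1)}S^0$.

Let $c\in\pi_{-2}R$ be the class of Theorem 2.2(2). Extend it to a map $y\colon\Sigma^{-2}V(0)\to R$, where $V(0)$ is the mod $2$ Moore spectrum. Choose $\tilde\eta\in\pi_2V(0)$ projecting to $\eta$ on the top cell, and put
$$\xi=y\circ\tilde\eta\in\pi_0R .$$
Let $\Lambda'\subset\Lambda$ be the kernel of $\pi_0R\to\pi_0L_{K(1)}R$.

**Lemma 5.1.**

1. *The element $\xi$ is detected by $x$. It has order $4$, both in $\pi_0R$ and in $\pi_0L_{K(1)}R$.*
2. *We have $\Lambda=\mathbb Z/4\{\xi\}\oplus\Lambda'$ and $\xi^2-2\xi\in\Lambda'$.*
3. *The element $\psi$ acts trivially on $\pi_0L_{K(1)}R$.*
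4. *The element $\eta\tau\xi\in\pi_1L_{K(1)}R$ is in the image of $\pi_1R$.*

*Proof.* (1) The class $2\tilde\eta$ is $\eta^2$ on the bottom cell. Hence $4\xi=0$, and $2\xi=\eta^2c$ is detected by $\eta^2\tilde\chi$. By Proposition 3.4, $2\xi$ is non-zero in $\pi_0L_{K(1)}R$, and elements of filtration at least $4$ in that group are killed by $2$. So $\xi$ has filtration exactly $2$. The only non-zero class in $H^2(\mathbb G^1,\mathbf E_2)$ is $x$.

(2) Let $\lambda\in\Lambda$. By Theorem 2.1(1), after subtracting a multiple of $\xi$ we may assume that $\lambda$ has filtration at least $4$, and that its class in filtration $4$ is a multiple of $\nu e$. By Proposition 3.3(2), its image in $\pi_0L_{K(1)}R$ then has filtration at least $6$, so it is zero. This gives the decomposition. The images of $\xi^2$ and $2\xi$ are both detected by $x^2=\eta^2\tilde\chi$, so they are equal.

(3) By Proposition 3.4, $\tau$ and $\xi$ generate $\pi_0L_{K(1)}R$ as a $\mathbb Z_2$-algebra. The class $\tau$ comes from the sphere, and $\xi$ is fixed by Theorem 2.3(1).

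(4) The class $\tilde\eta\cdot\eta\tau\in\pi_3L_{K(1)}V(0)$ projects to $\eta^2\tau=0$ on the top cell. It is therefore a multiple of $\nu$ on the bottom cell. Applying $y$ shows that $\eta\tau\xi$ is a multiple of $\nu c$. ∎

### 5.2. Units

**Proposition 5.2.** *The kernel of $\mathrm{Pic}^0(L_2)\to\kappa_2$ is $(\mathbb Z/2)^2$, and $\phi$ is injective on it.*

*Proof.* Let $A=\pi_0L_1\hat S=\pi_0L_{K(1)}\hat S$, with the filtration $F^s$ given by $\mathrm{SS}_{1,2}$. The generators for $Y=\hat S$ are the units of $A$. By Proposition 4.3, $u\mapsto X(\hat S,u)$ is a homomorphism from $A^\times$ onto the kernel. It vanishes on the subgroup $G$ generated by the images of $(\pi_0\hat S)^\times$ and $(\pi_0L_1S^0)^\times$.

*An upper bound.* Since $\psi$ fixes $\xi$, there is a lift $\hat\xi\in\pi_0\hat S$ of $\xi$. After adding $\eta\zeta$ if necessary, it is detected by $x$. The group $G$ contains $\mathbb Z_2^\times$. It also contains $1+z$ for each $z$ in the following table.

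| $z$ | $\tau$ | $\eta\zeta$ | $\hat\xi$ | $\hat\xi^2$ | $\eta\zeta\hat\xi$ | $\zeta\eta\tau\hat\xi$ |
|---|---|---|---|---|---|---|
| detected by | $\eta\zeta_1$ | $\eta\zeta$ | $x$ | $\eta^2\tilde\chi$ | $\eta\zeta x$ | $\eta^2\zeta_1\zeta x$ |

Only the last entry needs comment. It equals $\partial(\eta\tau\xi)$, so it comes from $\pi_0\hat S$ by Lemma 5.1(4).

Comparing with Proposition 3.4, we see that $A^\times/G$ is a quotient of the elementary abelian group $(1+F^4)/(1+F^6)\cong E_\infty^{4,4}$. More precisely, it is a quotient of the subspace
$$M=\mathbb F_2\{\eta\zeta_1x,\ \eta^2\zeta_1\zeta\}.$$

*A lower bound.* Let $u\in1+F^4$, and suppose that the class $\bar u$ of $u-1$ in filtration $4$ lies in $M$. Let $X=X(\hat S,u)$, and assume that $\phi(X)=0$. It suffices to prove that $\bar u=0$.

Since $d_3\iota=d_5\iota=0$, the class $\iota$ lifts to $\pi_0\mathrm{Tot}_5C^\bullet(X)$. Using the given trivializations of $L_{K(2)}X$ and $L_1X$, the square (3.1) produces elements
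$$g\in\pi_0\mathrm{Tot}_5L_{K(2)}C^\bullet(S^0),\qquad h\in\pi_0\mathrm{Tot}_5L_{K(1)}C^\bullet(S^0).$$
They satisfy $g=uh$ in $\pi_0\mathrm{Tot}_5L_{K(1)}L_{K(2)}C^\bullet(S^0)$.

Each of these three groups has a filtration whose non-zero quotients are a subgroup of $E_2^{0,0}$, a subgroup of $E_2^{2,2}$, and $E_2^{4,4}$. For the last quotient we use that $E_2^{1,2}$ is spanned by the permanent cycle $\eta$.

In filtration $0$, the elements $g$ and $h$ give the same $2$-adic unit. Dividing by it, we may assume that this unit is $1$. Then $g-1$ and $h-1$ have classes in $H_2^{2,2}$ and $H_1^{2,2}$ with the same image in $H_{1,2}^{2,2}$. Both classes vanish, by Proposition 3.3(1).

It follows that $\bar u$ lies in the image of $H_2^{4,4}\oplus H_1^{4,4}$. By Proposition 3.3(3), this image meets $M$ trivially. ∎

## 6. The image

We determine $\kappa'$ by working up the filtration $\kappa(\mathbb G^1)\subset\kappa(G_{48})\subset\kappa_2$.

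### 6.1. The spectra $X(\alpha)$

**Proposition 6.1.** *The spectrum $X(\alpha)$ lies in $\kappa'$ if and only if $\alpha\in1+\Lambda'$. The group $1+\Lambda'$ is cyclic of order $8$.*

*Proof.* The spectrum $L_{K(1)}X(\alpha)$ is the fiber of $\psi-\alpha$ on $L_{K(1)}R$. A generator therefore gives a unit $u\in\pi_0L_{K(1)}R$ with $\psi u=\alpha u$. By Lemma 5.1(3), $\alpha$ maps to $1$ in this ring. Conversely, if $\alpha$ maps to $1$, then $1\in\pi_0L_{K(1)}R$ lifts to the fiber, and any lift is a generator. This proves the first claim.

Theorem 2.2(2) and Lemma 5.1(2) show that the ideal $\Lambda'$ is additively cyclic of order $8$. Choose a generator $w$ and write
$$w^2=bw,\qquad\xi w=dw,\qquad\xi^2=2\xi+fw,\qquad b,d,f\in\mathbb Z/8 .$$
The coefficients $b$ and $d$ are even because $w$ and $\xi$ are nilpotent. Computing $\xi^2w$ in two ways gives $bf=d(d-2)=0$ in $\mathbb Z/8$.

If $4\mid b$, then $(1+w)^4=1+4w\ne1$, so $1+w$ has order $8$.

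Otherwise $4\mid f$. Then
$$(1+\xi)^4=(1+fw)^2=1,\qquad(1+2\xi)^2=1 .$$
The elements $1+\xi$ and $1+2\xi$ generate $1+\Lambda$ modulo $1+\Lambda'$. Since $1+\Lambda$ contains an element of order $8$ by Theorem 2.3(1), so does $1+\Lambda'$. ∎

### 6.2. The spectra $J(V)$

The next lemma says that the first differentials on a Thom class record the attaching maps $\eta$ and $\nu$ of the Thom spectrum. For $V=\mathbb C_\chi-\mathbb C$, the non-vanishing of $d_3\iota$ is already used in [BBG+b].

**Lemma 6.2.** *Let $V$ be a virtual complex representation, of dimension zero, of a finite quotient $Q$ of $\mathbb G$. In $\mathrm{SS}_2(J(V))$ we have*
$$d_3\iota=\eta\,c_1(V)\,\iota .$$
*If $c_1(V)=0$ in $H^2(Q,\mathbb Z)$, then*
$$d_5\iota=\pm\nu\,c_2(V)\,\iota .$$

*Proof.* For a spectrum $Z$, put $\mathrm{Fil}^tZ=\mathrm{Tot}\,\tau_{\ge t}L_{K(2)}C^\bullet(Z)$. The spectral sequence of this filtration is $\mathrm{SS}_2(Z)$ from the $E_2$-page on [Lev15, §6].

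Given a space $B$ with a virtual complex bundle $V$ of rank zero, consider the filtered spectrum $\lim_B\mathrm{Fil}^\bullet S^V$. The orientation of $V$ trivializes the graded pieces of the local system $\mathrm{Fil}^\bullet S^V$. So the $E_2$-term is the hypercohomology $H^*(B;C^*(\mathbb G,\mathbf E_t))$, generated by a Thom class $U$ of bidegree $(0,0)$.

Take $B=BQ$, and let $K$ be the kernel of $\mathbb G\to Q$. There are maps of filtered spectra
$$\lim_{BQ}\mathrm{Fil}^\bullet S^V\longrightarrow\lim_{BQ}\mathrm{Fil}^\bullet(\mathbf E^{hK}\wedge S^V)\longleftarrow\mathrm{Fil}^\bullet J(V).$$
The Morava module of $\mathbf E^{hK}$ is $\mathrm{map}(Q,\mathbf E_*)$, so the right-hand map is an isomorphism on $E_2$-terms. We obtain a map of spectral sequences to $\mathrm{SS}_2(J(V))$ which sends $U$ to $\iota$. By Shapiro's lemma, on $E_2$-terms it is the restriction
$$H^*(Q\times\mathbb G,\mathbf E_t)\to H^*(\mathbb G,\mathbf E_t)$$
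along the graph of $\mathbb G\to Q$. By naturality, it remains to compute $d_3U$ over $BU$ and $d_5U$ over $BSU$.

Over $BU$, the class $d_3U$ lies in
$$H^3(\mathbb G,\mathbf E_2)\oplus c_1\cdot H^1(\mathbb G,\mathbf E_2).$$
The first component vanishes, by restriction to a point. The second can be read off on the bottom cell $S^2\subset BU$. There $\lim S^V$ is the fiber of $\eta\colon S^0\to S^{-1}$. Hence $d_3U=c_1\eta\,U$.

Over $BSU$ we get $d_3U=0$. The class $d_5U$ lies in
$$H^5(\mathbb G,\mathbf E_4)\oplus c_2\cdot H^1(\mathbb G,\mathbf E_4).$$
No $d_3$ hits this group, because $H^2(\mathbb G,\mathbf E_2)$ consists of $d_3$-cycles. Again the first component vanishes. On the bottom cell $S^4\subset BSU$, the spectrum $\lim S^V$ is the fiber of an odd multiple of $\nu\colon S^0\to S^{-3}$, since $\pi_3SU\to\pi_3SO$ is onto. Hence $d_5U=\pm c_2\nu\,U$. ∎

**Corollary 6.3.** *We have $\kappa'\cap\kappa(G_{48})=\kappa'\cap\kappa(\mathbb G^1)\cong\mathbb Z/8$.*

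*Proof.* By Theorem 2.3(2), an element of $\kappa(G_{48})$ outside $\kappa(\mathbb G^1)$ has the form $J(\mathbb C_\chi-\mathbb C)\wedge Y$ with $Y\in\kappa(\mathbb G^1)$. We have $c_1(\mathbb C_\chi)=\tilde\chi$. So by Lemma 6.2, its class $d_3\iota$ restricts to $\eta\tilde\chi\,\iota\neq0$ on $\mathbb G^1$. By Corollary 4.4, such an element is not in $\kappa'$. Now apply Proposition 6.1. ∎

### 6.3. A six-dimensional representation

In [BBG+b], a generator of $\kappa_2/\kappa(G_{48})$ is obtained from Gross–Hopkins duality. We need a generator whose $K(1)$-localization we can control, and we construct one as a $J(V)$. The representation below comes from the standard procedure for unit groups of division algebras; see [BH06, Chapter 13].

**Lemma 6.4.** *There is a six-dimensional complex representation $\rho$ of a finite quotient of $\mathbb G$ on which the central element $-1$ acts by $-1$.*

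*Proof.* Let $i\in Q_8$ have order $4$, and put $L=\mathbb Q_2(i)\subset D$. Then $1+i$ generates the maximal ideal $T\mathcal O$. The reduced trace satisfies
$$\mathrm{tr}(T^{-1}\mathcal O)\subset\mathbb Z_2,\qquad\mathrm{tr}(T\mathcal O)\subset2\mathbb Z_2 .$$
Therefore
$$\lambda(1+2z)=(-1)^{\mathrm{tr}((1+i)z/2)}$$
defines a continuous character of the normal subgroup $U_2=1+2\mathcal O$ of $D^\times$. It is invariant under conjugation by $L^\times$. Taking $z=-1$ gives $\lambda(-1)=-1$.

The subgroup $(L^\times\cap U_2)\times\langle-2\rangle$ has finite index in $L^\times$. So there is a character $\theta$ of $L^\times$, of finite order, which agrees with $\lambda$ on $L^\times\cap U_2$ and is trivial on $-2$. Together, $\theta$ and $\lambda$ define a character of $L^\times U_2$.

Since $L$ contains a uniformizer of $D$, the index of $L^\times U_2$ in $D^\times$ is
$$|(\mathcal O/2)^\times|\big/|(\mathbb Z_2[i]/2)^\times|=12/2=6 .$$
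Let $\rho$ be the induced representation. It factors through a finite quotient of $D^\times/\langle-2\rangle=\mathbb G$. ∎

**Proposition 6.5.** *Let $V=\rho-\det\rho-\mathbb C^5$. Then $J(V)$ lies in $\kappa'$, and it generates $\kappa_2/\kappa(G_{48})$.*

*Proof.* We have $c_1(V)=0$. By Lemma 6.2, $d_3\iota=0$ and $d_5\iota=\pm\nu c_2(V)\iota$ in $\mathrm{SS}_2$. By Proposition 3.3(2), both $d_3\iota$ and $d_5\iota$ vanish in $\mathrm{SS}_{1,2}$. By Proposition 3.4, all later targets are zero. So $J(V)\in\kappa'$ by Corollary 4.4.

For any $Y\in\kappa_2$, the class $d_3\iota$ is a combination of $\eta\tilde\chi$ and $\zeta x$. Both restrict to zero on $G_{24}$. So, by Theorem 2.1(3), the class $d_5\iota$ in the spectral sequence for $\mathbf E^{hG_{24}}\wedge Y$ defines a homomorphism
$$\kappa_2/\kappa(G_{48})\longrightarrow\mathbb W/4\{\nu k\}.$$

The group $Q_8$ has a unique irreducible complex representation $\mathbb H$ on which $-1$ acts by $-1$. It is two-dimensional, it has trivial determinant, and $c_2(\mathbb H)$ generates $H^4(Q_8,\mathbb Z)\cong\mathbb Z/8$. Thus $\rho$ restricts to $3\mathbb H$ on $Q_8$, and $c_2(V)$ restricts to an odd multiple of $k$ on $G_{24}$.

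The image of $J(V)$ in $\mathbb W/4$ is therefore not divisible by $2$. So $J(V)$ is not divisible by $2$ in the cyclic group $\kappa_2/\kappa(G_{48})\cong\mathbb Z/8$, and it generates that group. ∎

## 7. Extensions

*Proof of Theorem 1.1.* By Corollary 6.3 and Proposition 6.5, there is an exact sequence
$$0\to\mathbb Z/8\to\kappa'\to\mathbb Z/8\to0 .$$
The group $\kappa_2$ has exponent $8$, so $\kappa'\cong(\mathbb Z/8)^2$. A free $\mathbb Z/8$-module is injective, so $\kappa'$ is a summand of $\kappa_2$. Hence $\kappa_2/\kappa'\cong(\mathbb Z/2)^3$. Together with Proposition 5.2, this gives the exact sequence in the theorem. The statement about $L_1X$ is Corollary 4.2.

It remains to determine the extension
$$0\to(\mathbb Z/2)^2\to\mathrm{Pic}^0(L_2)\to(\mathbb Z/8)^2\to0 .$$
For $X\in\mathrm{Pic}^0(L_2)$, the power $X^{\wedge8}$ lies in the left-hand group. By Corollary 4.2, $\phi(X^{\wedge8})=8\phi(X)=0$. So $X^{\wedge8}$ is trivial by Proposition 5.2. The sequence is thus an extension of $\mathbb Z/8$-modules with free quotient, and it splits. ∎

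*Proof of Corollary 1.2.* The spectra in (1) are the non-trivial elements of the kernel of $\mathrm{Pic}^0(L_2)\to\kappa_2$. Part (2) follows from Corollary 4.2, because $L_1$ factors through $L_2$.

For (3), let $Z$ be a finite spectrum with $L_{K(2)}Z\in\kappa_2$. Then $\mathbf E\wedge Z$ is already $K(2)$-local, so $\mathbf E\wedge Z\simeq\mathbf E$ and $L_2Z$ is invertible. Write $L_2Z\simeq\Sigma^dX$ with $X\in\mathrm{Pic}^0(L_2)$. The Morava modules $\Sigma^d\mathbf E_*$ and $\mathbf E_*$ are then isomorphic, and the action of the center of $\mathbb G$ forces $d=0$. So $L_{K(2)}Z$ lies in $\kappa'$, which has $64$ elements. ∎
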